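# The Ricci tensor of a spherical Kähler manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the Ricci tensor of every invariant Kähler metric on every smooth projective spherical variety, in terms of one convex function on the moment polytope. This extends Spiro's formula in cohomogeneity one and Delcroix's formulas for horosymmetric varieties. We also determine exactly which functions occur. It follows that any two cohomologous invariant Kähler metrics are joined by a smooth Mabuchi geodesic, and we obtain a closed formula for the Mabuchi functional.

## 1. Introduction

Let $K$ be a compact connected Lie group and $G=K^{\mathbb C}$. Spiro [Sp] considered compact Kähler $K$-manifolds of cohomogeneity one with $b_1=0$. He constructed a transversal curve, represented the Kähler and Ricci forms along it by curves $Z_\omega,Z_\rho$ in the Lie algebra, and computed $Z_\rho$ from $Z_\omega$. His proof uses the classification of homogeneous CR manifolds.

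These manifolds are the smooth projective *spherical* varieties of rank one (see [De4, §2]). Here spherical means that a Borel subgroup of $G$ has an open orbit.

**Previous results.** In higher rank, curvature formulas are known for the following classes:

- toric manifolds (Guillemin [Gui], Abreu [Ab], Donaldson [Do2]);
- homogeneous toric bundles (Podestà–Spiro and Raza; see [Do3, §4]);
- group compactifications (Delcroix [De1], Li–Zhou–Zhu [LZZ]);
- horosymmetric varieties (Delcroix [De2]).

The last class contains the others and is the largest for which I know such formulas. Its open orbits are bundles of symmetric spaces over flag manifolds, and the method uses the Cartan decomposition of the fibre. The Mabuchi functional is computed in [De2] under further assumptions. The introduction of [De2] calls it "a very challenging problem" to develop this theory uniformly for all spherical varieties.

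Algebraic existence criteria such as [De3] do cover general spherical varieties, but they do not describe the metrics. Smooth geodesics exist between invariant metrics on toric manifolds and toric bundles (Guan [Gua]), but not on general Kähler manifolds [LV].

**What is new.** For all smooth projective spherical varieties and all Kähler classes, without using any classification, we obtain:

- a normal form for invariant metrics (Theorem A);
- the full Ricci tensor and the scalar curvature (Theorem B);
- a characterization of the potentials of smooth metrics, and smoothness of geodesics (Theorem C);
- the Mabuchi functional (Theorem D).

We replace the Cartan decomposition by the cross-section of the moment map, and show that this cross-section is an explicit function of $(\lambda,\nabla u(\lambda))$, where $u$ is a symplectic potential. The Hessian of $u$ in the toric theory is replaced by a larger Hermitian matrix $\mathcal M_u$.

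Three ideas come from earlier work. The torus orbits in §2.3 are a version of Knop's twisted flats [Kn1]. Definition (1) is in the spirit of Witt Nyström's Chebyshev transform [WN]. The description of geodesics as Hamiltonian flows in imaginary time is due to Semmes [Se] and Donaldson [Do1]; see [BHKMN] for $T^*K$.

## 2. Statements

### 2.1. Notation

Fix a maximal torus $T_c\subset K$, its complexification $T$, and a Borel subgroup $B\supset T$. Put $\mathfrak t_{\mathbb R}=i\operatorname{Lie}T_c$. Linear forms on $\mathfrak t$ are extended to $\mathfrak g$ by zero on the root spaces. Let $\xi\mapsto\xi^\dagger$ be the antilinear map of $\mathfrak g$ that equals $-1$ on $\mathfrak k$.

Let $X$ be a smooth projective $G$-variety of dimension $n$ with an open $B$-orbit $X_0$. Let $P=LN$ be the stabilizer of $X_0$, with Levi factor $L\supset T$ and unipotent radical $N$. The local structure theorem [BLV] gives a point $x_0\in X_0$ whose stabilizer in $P$ is a group $L_0$ with $[L,L]\subset L_0\subset L$. Thus $X_0\cong N\times L/L_0$. In particular $X$ is rational and simply connected, and $X\setminus X_0$ is a divisor.

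Put $\mathfrak h=\mathfrak g_{x_0}$ and $K_0=K\cap L_0$. Choose $\mathfrak a\subset\mathfrak t_{\mathbb R}$, central in $\mathfrak l$, with $\mathfrak l=\mathfrak l_0\oplus\mathfrak a_{\mathbb C}$. Fix a basis $e_1,\dots,e_r$ of $\mathfrak a$. Identify $\mathfrak a^*$ with the annihilator of $\mathfrak l_0$ in $\mathfrak t_{\mathbb R}^*$. Define $s:X_0\to\mathfrak a$ by
$$s(g\exp(-a)x_0)=2\operatorname{Re}a\qquad(g\in N,\ a\in\mathfrak a_{\mathbb C}).$$
If $f_\nu$ is the $B$-eigenfunction of weight $\nu$ with $f_\nu(x_0)=1$, then $\langle\nu,s\rangle=\log|f_\nu|^2$.

The letters $\alpha,\beta$ run over the $m=n-r$ roots of $N$. Choose root vectors $E_\alpha$, and put
$$E_{-\alpha}=E_\alpha^\dagger,\quad H_\alpha=[E_\alpha,E_{-\alpha}],\quad \lambda_\alpha=\lambda(H_\alpha),\quad \Lambda=\operatorname{diag}(\lambda_\alpha),\quad \Pi(\lambda)=\prod_\alpha\lambda_\alpha,\quad \varkappa=\sum_\alpha\alpha .$$

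An element $\xi\in\mathfrak g$ also denotes the holomorphic vector field $\xi F(x)=\partial_\tau F(e^{\tau\xi}x)|_{\tau=0}$. For a $(1,0)$-vector $v$, write $\hat v=v+\bar v$. The fields $e_j,E_\alpha$ form a frame on $X_0$. Their wedge product $\Theta$ is a $P$-eigensection of $K_X^{-1}$ of weight $\varkappa$.

We identify $\sigma=i\sum h_{a\bar b}\,dz^a\wedge d\bar z^b$ with the Hermitian form $h$, linear in its first argument. We write $|\Theta|^2_\sigma$ for the Gram determinant of the frame. For a Kähler form $\omega$,
$$\rho=-i\partial\bar\partial\log|\Theta|_\omega^2,\qquad \operatorname{Scal}=\operatorname{tr}_\omega\rho=n\rho\wedge\omega^{n-1}/\omega^n .$$

### 2.2. Moment maps and the symplectic potential

A $G$-linearized line bundle $\mathcal L$ with a $K$-invariant metric has a curvature form $\sigma\in2\pi c_1(\mathcal L)$ and a moment map $\mu:X\to\mathfrak g^*$, given by
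$$\mu_\xi(x)=\partial_\tau\log|e^{\tau\xi}v|^2\big|_{\tau=0},\qquad 0\ne v\in\mathcal L_x .$$
We call any real linear combination of such pairs $(\sigma,\mu)$ an *equivariant form*. The trivial bundle with metric $e^{-\varphi}$ gives $\sigma=i\partial\bar\partial\varphi$ and $\mu_\xi=-\xi\varphi$.

Let $\omega$ be a $K$-invariant Kähler form. Since $H^{2,0}(X)=0$, the $\partial\bar\partial$-lemma lets us write $\omega=\sum c_i\sigma_i$, where $c_i\ge0$ and the $\sigma_i$ are curvature forms of very ample linearized bundles $\mathcal L_i$. Let $\mu$ be the corresponding moment map. Let $\mu^+(x)$ be the dominant element of $K\mu(x)$. Put $\Delta=\mu^+(X)$, with relative interior $\Delta^\circ$.

Choose nonzero $B$-eigensections $v_i$ of $\mathcal L_i$, of weights $\chi_i$. Put $\chi=\sum c_i\chi_i$ and $\mathbb A=\chi+\mathfrak a^*$. For $\lambda\in\mathbb A$ define
$$\phi=-\sum c_i\log|v_i|^2,\qquad \phi_\lambda=\phi-\langle\lambda-\chi,s\rangle,\qquad u(\lambda)=-\inf_{X_0}\phi_\lambda. \tag{1}$$
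We call $u$ the *symplectic potential*. For $\omega+i\partial\bar\partial\varphi$ we use $\phi+\varphi$ in place of $\phi$.

On $\mathbb A$ we use the coordinates $\lambda_j=\lambda(e_j)$, and we write $\nabla u=\sum(\partial_ju)e_j\in\mathfrak a$.

### 2.3. The matrix $\mathcal M_u$

The restriction $\vartheta=\mu(x_0)|_{\mathfrak h}$ is a linear combination of the isotropy characters of the $\mathcal L_i$. It does not depend on the metrics.

**Lemma 1.** *If $\lambda\in\mathbb A$ and $\Pi(\lambda)\ne0$, there is a unique $g_\lambda\in N$ with*
$$\lambda\circ\operatorname{Ad}g_\lambda=\vartheta\quad\text{on }\mathfrak h. \tag{2}$$
*It is rational in $\lambda$, regular where $\Pi\neq0$, and commutes with $L_0$.*

*Proof.* The divisor of $v_i$ is $P$-stable, so $v_i$ is a $P$-eigensection. Hence $\lambda$ is a character of $\mathfrak p$, and it agrees with $\vartheta$ on $\mathfrak p\cap\mathfrak h=\mathfrak l_0$. Since $\mathfrak g=\mathfrak p+\mathfrak h$, exactly one linear form $\tilde\lambda$ extends both $\lambda|_{\mathfrak p}$ and $\vartheta$.

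For $g=\exp\sum t_\alpha E_\alpha$ we have $\lambda\circ\operatorname{Ad}g=\lambda$ on $\mathfrak p$. So (2) amounts to the equations $\lambda(\operatorname{Ad}(g)E_{-\alpha})=\tilde\lambda(E_{-\alpha})$. The left side is $\lambda_\alpha t_\alpha$ plus a polynomial in $\lambda$ and the $t_\beta$ of smaller height. This triangular system has a unique solution. Conjugation by $L_0$ preserves (2), which gives the last claim. ∎

For $s\in\mathfrak a$ put $y(\lambda,s)=\exp(-s/2)g_\lambda x_0$. This point $y$ is fixed by $L_0$, and $\mathfrak g=\mathfrak g_y\oplus\mathfrak a_{\mathbb C}\oplus\mathfrak n$. So there are unique matrices $R,S$ such that
$$\zeta_\alpha:=E_{-\alpha}+\sum_jR_{j\alpha}e_j+\sum_\beta\lambda_\beta^{-1}S_{\beta\alpha}E_\beta\ \in\ \mathfrak g_y. \tag{3}$$
They are rational in $\lambda$, and
$$R_{j\alpha}(\lambda,s)=e^{-\alpha(s)/2}R_{j\alpha}(\lambda,0),\qquad S_{\beta\alpha}(\lambda,s)=e^{-(\alpha+\beta)(s)/2}S_{\beta\alpha}(\lambda,0). \tag{4}$$
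By (2), $\lambda$ is a character of $\mathfrak g_y$. Thus $0=\lambda([\zeta_\alpha,\zeta_\beta])=S_{\beta\alpha}-S_{\alpha\beta}$, and $S$ is symmetric. Put $\delta_\alpha=\operatorname{tr}(\operatorname{ad}\zeta_\alpha\,|\,\mathfrak g/\mathfrak g_y)$. All these quantities are computed from $(\mathfrak h,\vartheta)$ by linear algebra.

For any smooth function $u$, evaluate them at $s=\nabla u(\lambda)$. Define $y_u(\lambda)=y(\lambda,\nabla u(\lambda))$, $\ \Xi_u(kK_0,\lambda)=k\,y_u(\lambda)$, and
$$\mathcal M_u=\begin{pmatrix}\nabla^2u&R&\bar R\\ \bar R^{t}&\Lambda&\bar S\\ R^{t}&S&\Lambda\end{pmatrix},\qquad Q=\Lambda-\bar S\Lambda^{-1}S. \tag{5}$$
The matrix $\mathcal M_u$ is Hermitian. Denote the entries of its inverse by $W^{jk},W^{j\alpha},W^{\alpha\beta}$, where Latin indices refer to the first block and Greek indices to the second.

### 2.4. The theorems

**Theorem A.** *Let $\omega$ be a $K$-invariant Kähler form on $X$, with symplectic potential $u$.*

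1. *$\Delta$ spans $\mathbb A$. On $\Delta^\circ$, all $\lambda_\alpha$ are positive, $u$ is smooth, and $\mu(y_u(\lambda))=\lambda$. The map $\Xi_u$ is a diffeomorphism from $K/K_0\times\Delta^\circ$ onto the dense open set $X^\circ=(\mu^+)^{-1}(\Delta^\circ)$.*
2. *$\mathcal M_u$ is positive definite. At $y_u(\lambda)$ the vectors $e_j,\zeta_\alpha^\dagger$ form a basis of $T^{1,0}X$, and*
$$h(e_j,e_k)=W^{jk},\qquad h(e_j,\zeta_\alpha^\dagger)=0,\qquad h(\zeta_\alpha^\dagger,\zeta_\beta^\dagger)=Q_{\alpha\beta}. \tag{6}$$
*Moreover, for a constant $c>0$ independent of $\omega$,*
$$|\Theta|_\omega^2=c\,\Pi^3/\det\mathcal M_u. \tag{7}$$

Let $Z$ be the moment map of $K_X^{-1}$ with the metric induced by $\omega$. Along $y_u$, it is the analogue of Spiro's curve $Z_\rho$.

**Theorem B.** *At $y_u(\lambda)$ we have $Z|_{\mathfrak l}=\varkappa+z$, where $z\in\mathfrak a^*$ has components*
$$z_j=\gamma_j-\frac1\Pi\sum_k\partial_k(\Pi W^{jk}),\qquad \gamma_j=2\sum_\alpha\alpha(e_j)(\lambda_\alpha W^{\alpha\alpha}-1). \tag{8}$$
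*With $q_\alpha=\delta_\alpha-\sum_jR_{j\alpha}Z(e_j)$, the remaining components of $Z$ are*
$$\big(Z(E_\alpha)\big)_\alpha=\Lambda Q^{-1}(\bar q-\bar S\Lambda^{-1}q),\qquad Z(E_{-\alpha})=\overline{Z(E_\alpha)}. \tag{9}$$
*The Ricci tensor, as a Hermitian form, is*
$$\begin{aligned}\operatorname{Ric}(\xi,\zeta_\alpha^\dagger)&=Z([\xi,\zeta_\alpha])\qquad(\xi\in\mathfrak g),\\ \operatorname{Ric}(e_j,e_k)&=\sum_lW^{jl}\partial_lz_k-2\operatorname{Re}\sum_\alpha\alpha(e_k)W^{j\alpha}Z(E_\alpha).\end{aligned} \tag{10}$$
*The scalar curvature is*
$$\operatorname{Scal}=-\frac1\Pi\sum_{j,k}\partial_j\partial_k(\Pi W^{jk})+\frac1\Pi\sum_j\partial_j(\Pi\gamma_j)+\sum_\alpha\frac{\varkappa(H_\alpha)}{\lambda_\alpha}. \tag{11}$$

Here $\partial_j$ is the total derivative in $\lambda_j$. In the toric case $m=0$, and (11) is Abreu's formula.

Now fix an invariant Kähler form $\omega_0$, with data $h_0,\mu_0,\phi_0,u_0$. Let
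$$\mathcal H=\{\varphi\in C^\infty(X)^K:\ \omega_0+i\partial\bar\partial\varphi>0\}.$$
Let $\mathcal C$ be the space of functions $f$ on $\Delta^\circ$ such that $f\circ\mu_0^+$ extends smoothly to $X$. Thus $\mathcal C\cong C^\infty(X)^K$; Knop [Kn3] describes this space by a finite reflection group.

**Theorem C.** *The map $\varphi\mapsto u$ is a bijection from $\mathcal H$ onto*
$$\mathcal U=\Big\{u\in u_0+\mathcal C:\ \mathcal M_u>0\text{ on }\Delta^\circ,\ \ \inf_{\Delta^\circ}\frac{\det\mathcal M_u}{\det\mathcal M_{u_0}}>0\Big\}.$$
*The set $\mathcal U$ is convex, and its segments correspond to smooth Mabuchi geodesics. In particular, any two elements of $\mathcal H$ are joined by a geodesic in $\mathcal H$ that is smooth on $[0,1]\times X$.*

Give $\mathbb A$ the Euclidean structure of the coordinates $\lambda_j$. In §4 we show that $\Delta=\{\ell_D\ge0\}$, for explicit affine functions $\ell_D$ indexed by the components $D$ of $X\setminus X_0$. On a facet, let $d\varsigma$ be Euclidean measure multiplied by the minimum of $\operatorname{ord}_D\Theta/|\nabla\ell_D|$ over those $D$ for which $\ell_D$ vanishes on the facet. Let $\overline{\operatorname{Scal}}$ be the mean scalar curvature.

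**Theorem D.** *Up to a positive normalizing factor, the Mabuchi functional based at $\omega_0$ is, for $u=u_0+f\in\mathcal U$,*
$$\mathcal K(u)=-\int_\Delta\log\frac{\det\mathcal M_u}{\det\mathcal M_{u_0}}\,\Pi\,d\lambda+\int_{\partial\Delta}f\,\Pi\,d\varsigma+\int_\Delta f\Big(\sum_\alpha\frac{\varkappa(H_\alpha)}{\lambda_\alpha}-\overline{\operatorname{Scal}}\Big)\Pi\,d\lambda .$$

## 3. Moment map identities

Let $(\sigma,\mu)$ be any equivariant form, with Hermitian form $h$. By definition, $\mu$ is $K$-equivariant, $\mu_{\xi^\dagger}=\overline{\mu_\xi}$, and $\bar v(\mu_\xi)=-h(\xi,v)$. Hence
$$d\mu_\xi(\hat v)=-h(\xi,v)-h(v,\xi^\dagger). \tag{12}$$
For $\kappa\in\mathfrak k$ this says $\sigma(\hat\kappa,\cdot)=-i\,d\mu_\kappa$. Equivariance gives $d\mu_\xi(\hat\kappa)=\mu([\xi,\kappa])$. Comparing with (12) and extending antilinearly, we get
$$h(\xi,\eta)-h(\eta^\dagger,\xi^\dagger)=\mu([\xi,\eta^\dagger])\qquad(\xi,\eta\in\mathfrak g). \tag{13}$$
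In particular $h(e_j,e_k)$ is real and symmetric.

Now take the data of §2.2. From $v_i(px)=\chi_i(p)^{-1}p\,v_i(x)$ we obtain, on $X_0$,
$$\xi\phi_\lambda=\lambda(\xi)-\mu_\xi,\qquad\text{and likewise}\qquad \xi\log|\Theta|_\omega^2=Z_\xi-\varkappa(\xi)\qquad(\xi\in\mathfrak p). \tag{14}$$

On isotropy algebras $\mu$ is given by the isotropy characters, so $\mu(gx_0)\circ\operatorname{Ad}g=\vartheta$ on $\mathfrak h$ for all $g\in G$. Put $\Sigma=\exp(\mathfrak a)Nx_0$. For $y\in\Sigma$ and $\lambda\in\mathbb A$ with $\Pi(\lambda)\neq 0$, Lemma 1 gives
$$\mu(y)=\lambda\text{ on }\mathfrak g_y\iff y=y(\lambda,s(y)). \tag{15}$$

We also use *Moser's isotopy*. Suppose that $\varphi$ is invariant and that $\omega_t=\omega+t\,i\partial\bar\partial\varphi$ is Kähler for $0\le t\le1$. Define $V_t$ by $h_t(\cdot,V_t)=-\frac12\partial\varphi$. By (12), the flow $\psi_t$ of $\hat V_t$ satisfies $\mu_t\circ\psi_t=\mu$.

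Finally, we quote two theorems.

**(K)** For a compact connected Hamiltonian $K$-manifold, the fibres of $\mu$ are connected and $\mu^+:X\to\Delta$ is open ([Ki]; [Kn2, Theorems 2.2, 2.6, 4.2]).

**(M)** If $\omega$ is the curvature of an ample linearized bundle $\mathcal L$, then $\Delta$ is the closure of the set of $\nu/k$, where $\nu$ is the weight of a $B$-eigensection of $\mathcal L^k$ ([Mu], [Br]). Moser's isotopy reduces this to the Fubini–Study case treated there.

## 4. The cross-section: proof of Theorem A(1)

**Step 1: a polyhedron.** The function $\phi_\lambda$ is a real linear combination of the $-\log|v_i|^2$ and $-\log|f_\nu|^2$. Let $\ell_D(\lambda)$ be the same combination of the orders of $v_i$ and $f_\nu$ along $D$. This is affine in $\lambda$. If $t_D$ is a local equation of $D$, then locally on $X$
$$\phi_\lambda=-\sum_D\ell_D(\lambda)\log|t_D|^2+\text{smooth}.$$
Define $\mathcal P=\{\ell_D\ge0\ \forall D\}$ and $\mathcal P^\circ=\{\ell_D>0\ \forall D\}$ in $\mathbb A$.

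For large $k$, the sections of $\mathcal L_i^k$ vanishing on $X\setminus X_0$ form a nonzero $B$-module. It contains an eigenvector $v_i^kf_{\nu_i}$. Then $\chi+\sum c_i\nu_i/k\in\mathcal P^\circ$. So $\mathcal P^\circ$ is nonempty, and it is the interior of $\mathcal P$.

**Step 2: $\lambda_\alpha>0$ on $\mathcal P^\circ$.** Let $\alpha$ be a simple root of $G$ occurring in $N$, and let $P_\alpha$ be its minimal parabolic subgroup. Pull $D$ back by $g\mapsto gx_0$ to an effective divisor on $B\backslash P_\alpha\cong\mathbb P^1$, of degree $d_D$. Some $d_D$ is positive, because $P_\alpha$ does not preserve $X_0$.

A rational $B$-eigensection $v$ of weight $\nu$ gives a function $\tilde v(g)=g^{-1}v(gx_0)$ with $\tilde v(bg)=\nu(b)^{-1}\tilde v(g)$. This is a rational section of a bundle of degree $\langle\nu,\alpha^\vee\rangle$ on $B\backslash P_\alpha$. By linearity,
$$\langle\lambda,\alpha^\vee\rangle=\sum_Dd_D\,\ell_D(\lambda)>0 .$$
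Also $\lambda$ vanishes on the coroots of $L$. So $\lambda$ is dominant, all $\lambda_\alpha$ are positive, and the stabilizer of $\lambda$ in $K$ is $K\cap L$.

**Step 3: critical points.** Let $\lambda\in\mathcal P^\circ$. Then $\phi_\lambda$ tends to $+\infty$ at $X\setminus X_0$. It is $T_c$-invariant and $X_0=T_c\Sigma$, so it has a minimum at some $y\in\Sigma$. By (14) and $\mathfrak p+\mathfrak p^\dagger=\mathfrak g$, its critical set is $\mu^{-1}(\lambda)\cap X_0$.

Let $0\ne\xi=a+\sum b_\alpha E_\alpha\in\mathfrak a\oplus\mathfrak n$. By (12)–(14), at $y$ we have
$$\hat\xi\hat\xi\phi_\lambda=2h(\xi,\xi)+2\operatorname{Re}h(\xi,\xi^\dagger)=|\xi+\xi^\dagger|_h^2+\sum\lambda_\alpha|b_\alpha|^2>0 .$$
So $y$ is a nondegenerate critical point of $\phi_\lambda|_\Sigma$. Hence $T_cy$ is open and closed in $\mu^{-1}(\lambda)$, and (K) gives $\mu^{-1}(\lambda)=T_cy$.

The function $s$ is constant on $T_cy$. By (15), $y=y(\lambda,s(y))$ is therefore the only critical point in $\Sigma$. By the implicit function theorem it depends smoothly on $\lambda$, and on any smooth parameters in $\phi$. Differentiating $u(\lambda)=-\phi_\lambda(y)$ gives $\nabla u=s(y)$. Thus $y=y_u(\lambda)$.

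**Step 4: $\Delta=\mathcal P$.** Step 3 gives $\mathcal P\subset\Delta$. For rational $c_i$, (M) gives $\Delta\subset\mathcal P$, because eigensections vanish to nonnegative order along each $D$. For fixed $x$, the condition $\mu^+(x)\in\mathcal P$ is closed in the $c_i$. So it also holds for real $c_i$. By (K), $X^\circ$ is dense.

**Step 5: the map $\Xi_u$.** The stabilizer of $y_u(\lambda)$ in $K$ lies in $K\cap L$. It therefore lies in a $P$-conjugate of $L_0$, and projecting $P\to L$ shows that it equals $K_0$. So $\Xi_u$ is a bijection onto $X^\circ$. It is an immersion, since $\mu\circ\Xi_u(kK_0,\lambda)=k\lambda$ and $\Xi_u$ embeds each $K/K_0\times\{\lambda\}$. Both sides have real dimension $2n$, so it is a diffeomorphism. ∎

## 5. The metric: proof of Theorem A(2)

In this section $u$ is any smooth function on $\Delta^\circ$. Write a tangent vector to $K/K_0\times\Delta^\circ$ at $(K_0,\lambda)$ as $(\ell,\theta,w)\in\mathbb R^r\times\mathbb R^r\times\mathbb C^m$. Here $\ell=\dot\lambda$, and the component along $K/K_0$ is
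$$\kappa=i\sum\theta_je_j+\sum(w_\alpha E_{-\alpha}-\bar w_\alpha E_\alpha)\in\mathfrak k .$$

**Lemma 2.** *Write $d\Xi_u(\ell,\theta,w)=\hat\xi$ with $\xi=\sum a_je_j+\sum b_\alpha E_\alpha$ and $a_j,b_\alpha\in\mathbb C$. Then*
$$\mathcal M_u\begin{pmatrix}\ell\\ w\\ \bar w\end{pmatrix}=-\begin{pmatrix}2\operatorname{Re}a\\ \Lambda\bar b\\ \Lambda b\end{pmatrix},\qquad \operatorname{Im}a=\theta-\operatorname{Im}(Rw). \tag{16}$$
*Consequently, let $dk$ be an invariant volume form on $K/K_0$. There is a constant $C_1\ne0$ such that, for every $u$ and every invariant real $(1,1)$-form $\sigma$,*
$$\Xi_u^*\sigma^n=C_1\,|\Theta|^2_\sigma(y_u)\,\Pi^{-2}\det\mathcal M_u\;d\lambda\,dk. \tag{17}$$

*Proof.* Let $g=\exp(-\nabla u/2)g_\lambda$, and differentiate in the direction $\ell$. Then
$$\eta:=\dot gg^{-1}=-\tfrac12\nabla^2u\,\ell+\sum\eta_\alpha E_\alpha$$
for some numbers $\eta_\alpha$. Differentiating the identity $\lambda\circ\operatorname{Ad}g|_{\mathfrak h}=\vartheta$ gives $\ell(\zeta)+\lambda([\eta,\zeta])=0$ for $\zeta\in\mathfrak g_y$. For $\zeta=\zeta_\alpha$ this reads $(R^t\ell)_\alpha+\lambda_\alpha\eta_\alpha=0$.

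Now reduce $\eta+\kappa$ modulo $\mathfrak g_y$ using (3). We get
$$a=-\tfrac12\nabla^2u\,\ell+i\theta-Rw,\qquad -\Lambda b=R^t\ell+Sw+\Lambda\bar w .$$
This is (16). The vectors $(\ell,w,\bar w)$ make up a real form of $\mathbb C^{r+2m}$ preserved by $\mathcal M_u$. So the real determinant of $(\ell,\theta,w)\mapsto(a,b)$ is a constant multiple of $\Pi^{-2}\det\mathcal M_u$. This gives (17). ∎

**Lemma 3.** *Let $(\omega,\mu)$ be an equivariant form, not necessarily positive, with $\mu(y_u(\lambda))=\lambda$ on $\Delta^\circ$. Then, for a constant $C_2\ne0$ independent of $\omega$ and $u$,*
$$\Xi_u^*\omega^n=C_2\,\Pi\,d\lambda\,dk. \tag{18}$$
*If $(\sigma,\mu')$ is any equivariant form and $\nu=\mu'\circ y_u$, then*
$$\operatorname{tr}_\omega\sigma=\sum_j\partial_j\nu(e_j)+\sum_\alpha\nu(H_\alpha)/\lambda_\alpha. \tag{19}$$
*Moreover (6) and (7) hold, and $\omega$ is positive at $y_u(\lambda)$ if and only if $\mathcal M_u(\lambda)>0$.*

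*Proof.* By §3,
$$\Xi_u^*\sigma(\kappa,\kappa')=-i\nu([\kappa,\kappa']),\qquad \Xi_u^*\sigma(\kappa,\partial_j)=-i\,\partial_j\nu(\kappa).$$
So the $\theta$-space is isotropic for every $\sigma$. For $\sigma=\omega$ we have $\nu=\lambda$. Then the $w_\alpha$-planes are orthogonal to each other and to the $(\ell,\theta)$-space. The form on the $w_\alpha$-plane is proportional to $\lambda_\alpha$, and $\theta$ is paired with $\ell$ by the identity matrix. The Pfaffian gives (18). The logarithmic derivative at $t=0$ of the Pfaffian of $\omega+t\sigma$ gives (19).

Comparing (17) with (18) gives (7), with $c=C_2/C_1$. In particular $\mathcal M_u$ is invertible. By (16),
$$\hat e_j=d\Xi_u(\ell,\theta,w)\quad\text{with}\quad \ell_k=-2W^{kj},\quad w_\alpha=-2W^{\alpha j}. \tag{20}$$
Hence $d\mu_{e_k}(\hat e_j)=\ell_k+\lambda([e_k,\kappa])=-2W^{kj}$. By (12), this is the first formula of (6). Since $\zeta_\alpha$ vanishes at $y_u(\lambda)$, (13) gives $h(\xi,\zeta_\alpha^\dagger)=\lambda([\xi,\zeta_\alpha])$. This yields the other two formulas.

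Let $\mathcal N$ be the lower right $2m\times2m$ block of $\mathcal M_u$. Then $Q$ is the Schur complement of the positive block $\Lambda$ in $\mathcal N$.

If $\mathcal M_u>0$, then $(W^{jk})>0$ and $Q>0$. So the $n$ vectors in (6) have a positive definite Gram matrix. They form a basis, and $h>0$.

Conversely, if $h>0$, then $(W^{jk})>0$ and $Q\ge0$, so $\mathcal N\ge0$. Jacobi's identity $\det(W^{jk})=\det\mathcal N/\det\mathcal M_u$ shows that $\mathcal N>0$. The Schur complement of $\mathcal N$ in $\mathcal M_u$ is $(W^{jk})^{-1}>0$. Hence $\mathcal M_u>0$. ∎

Theorem A(2) follows from Theorem A(1) and Lemma 3.

We record one more consequence. Let $\omega$ be Kähler and let $F=f\circ\mu^+$ on $X^\circ$. At $y_u(\lambda)$ we have $dF=\sum(\partial_kf)\,d\mu_{e_k}$, so by (12)
$$\partial F=-h(\cdot,\nabla f). \tag{21}$$

## 6. Curvature: proof of Theorem B

The algebra $\mathfrak l_0$ fixes $y_u(\lambda)$. So (14) gives $Z|_{\mathfrak l}=\varkappa+z$, with $z\in\mathfrak a^*$ and $2z_j=\hat e_j\log|\Theta|^2_\omega$.

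Regard the matrix (5) as a function $\mathcal M$ of independent variables $\lambda$, $s$ and $\nabla^2u$. Multiply it on both sides by $\operatorname{diag}(1,e^{\alpha(s)/2},e^{\alpha(s)/2})$. By (4), the only entries that still depend on $s$ are the diagonal entries $\lambda_\alpha e^{\alpha(s)}$, each of which occurs twice. The two corresponding diagonal entries of the inverse are equal, by the conjugation symmetry of (5). Therefore
$$\partial_{s_j}\log\det\mathcal M=2\sum_\alpha\alpha(e_j)\lambda_\alpha W^{\alpha\alpha}-2\varkappa(e_j)=\gamma_j. \tag{22}$$

Let $Y_j$ be the $K$-invariant vector field on $X^\circ$ that equals $\hat e_j$ along $y_u$. We compute its divergence with respect to $\omega^n$ in two ways.

By (20), $Y_j$ is the sum of $-2\sum_kW^{kj}\partial_k$ and an invariant field tangent to $K/K_0$. On each compact orbit the latter has constant divergence, which must be zero. So (18) gives
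$$\operatorname{div}Y_j=-\frac2\Pi\sum_k\partial_k(\Pi W^{jk}).$$

On the other hand, put $u_t=u-2t\lambda_j$. Then $y_{u_t}=\exp(te_j)y_u$, so the family $\Xi_{u_t}$ has initial velocity $Y_j$. Apply (17) to $u_t$ and the fixed form $\omega$, and differentiate at $t=0$. Using (22), we get
$$\operatorname{div}Y_j=2z_j-2\gamma_j .$$
This proves (8).

On $\mathfrak g_y$, the form $Z$ is the isotropy character of $K_X^{-1}$, so $Z(\zeta_\alpha)=\delta_\alpha$. Put $p_\alpha=Z(E_\alpha)/\lambda_\alpha$. By (3), $\Lambda\bar p+Sp=q$. Eliminating $\bar p$ from this equation and its conjugate gives $Qp=\bar q-\bar S\Lambda^{-1}q$. This is (9).

The first line of (10) is (13) for the equivariant form $(\rho,Z)$. For the second, (12) and (20) give
$$-2\operatorname{Ric}(e_j,e_k)=dZ_{e_k}(\hat e_j)=\sum_l\ell_l\,\partial_lz_k+Z([e_k,\kappa]).$$
Here $Z([e_k,\kappa])=-2\operatorname{Re}\sum\alpha(e_k)\bar w_\alpha Z(E_\alpha)$, with $\ell_l=-2W^{jl}$ and $\bar w_\alpha=-2W^{j\alpha}$. This gives the second line.

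Finally, (19) gives
$$\operatorname{Scal}=\frac1\Pi\sum_j\partial_j(\Pi z_j)+\sum_\alpha\frac{\varkappa(H_\alpha)}{\lambda_\alpha},$$
which is (11). ∎

**Corollary.** *Let $X$ be Fano and $\omega\in2\pi c_1(X)$. In §2.2 take $\mathcal L_1=K_X^{-k}$, $v_1=\Theta^k$ and coefficient $1/k$. Then $\omega$ is Kähler–Einstein if and only if*
$$\det\mathcal M_u=\mathrm{const}\cdot\Pi^3\exp\big(\langle\lambda-\varkappa,\nabla u\rangle-u\big).$$

*Proof.* The function $\phi+\log|\Theta|^2_\omega$ extends to a smooth invariant potential for $\omega-\rho$. So $\rho=\omega$ exactly when this function is constant along $y_u$. Now use (7) and $\phi(y_u)=\langle\lambda-\varkappa,\nabla u\rangle-u$. ∎

## 7. Potentials and geodesics: proof of Theorem C

In this section $X^\circ$ refers to $\omega_0$, and $y_0=y_{u_0}$. For $f\in\mathcal C$, let $F$ be the smooth extension of $f\circ\mu_0^+$. By (21), a constant multiple $Y$ of the Hamiltonian field of $F$ has the flow
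$$k\,y_0(\lambda)\longmapsto k\exp(-i\theta\nabla f(\lambda)/2)\,y_0(\lambda),\qquad\theta\in\mathbb R.$$
The main point is to continue this flow to complex time, smoothly across $X\setminus X^\circ$.

**Lemma 4.** *If $f\in\mathcal C$, then $\nabla f$ is bounded.*

*Proof.* Embed $X$ smoothly and equivariantly in a unitary $K$-module. Decompose $y=y_0(\lambda)=\sum y_\nu$ according to the weights $\nu$ of $\mathfrak a$. For $\eta\in\mathfrak a$, differentiate $Y$ along the curve $e^{it\eta}y$. Since $Y$ has bounded derivative on $X$,
$$\sum_\nu\nu(\nabla f)^2\nu(\eta)^2|y_\nu|^2\le C\sum_\nu\nu(\eta)^2|y_\nu|^2,$$
with $C$ independent of $\lambda$ and $\eta$.

The weights with $y_\nu\ne0$ span $\mathfrak a^*$, because $i\mathfrak a$ acts locally freely at $y$. Choose $\nu_1,\dots,\nu_r$ successively, so that $\nu_j$ maximizes $|y_\nu|$ among the weights outside the span of its predecessors. Let $(\eta_j)$ be the dual basis. If $\nu(\eta_j)\ne0$, then $|y_\nu|\le|y_{\nu_j}|$. Taking $\eta=\eta_j$ therefore gives
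$$\nu_j(\nabla f)^2\le C\sum_\nu\nu(\eta_j)^2 .$$
Only finitely many bases $(\nu_j)$ can occur, so $\nabla f$ is bounded. ∎

**Lemma 5.** *For $f\in\mathcal C$, the map $\Psi_\tau(k\,y_0(\lambda))=k\exp(-\tau\nabla f(\lambda)/2)\,y_0(\lambda)$ extends to a smooth map $\mathbb C\times X\to X$, holomorphic in $\tau$.*

*Proof.* On $X^\circ$ we have $\Psi_\tau(x)=e^{\tau\xi(x)}x$, where $\xi(x)=-\frac12\operatorname{Ad}(k)\nabla f(\lambda)$ is bounded by Lemma 4.

Let $x_\iota\in X^\circ$ converge to $x_*\in X$. Pass to a subsequence along which $\xi(x_\iota)\to\xi_*$. Then $\Psi_\tau(x_\iota)\to e^{\tau\xi_*}x_*$, locally uniformly in $\tau$. For imaginary $\tau$, this limit is the trajectory of $Y$ through $x_*$. By the identity theorem, the limit depends only on $x_*$. So $\Psi$ extends continuously, and holomorphically in $\tau$.

To prove smoothness, fix $x_*$, $\xi_*$ and a radius $\varrho>0$. For $x$ near $x_*$ and $|\tau|\le\varrho$, the point $e^{-\tau\xi_*}\Psi_\tau(x)$ stays in one holomorphic chart around $x_*$. Multiply one of its coordinates by a smooth cutoff function of $x$, and let $\Gamma(\tau,p)$ be the Fourier transform in $x$.

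The function $\Gamma$ is holomorphic in $\tau$ and uniformly bounded. For imaginary $\tau$, the map $\Psi_\tau$ is the flow of the smooth field $Y$. So on the imaginary diameter, $|\Gamma|\le C_k(1+|p|)^{-k}$ for every $k$. Apply the two-constants theorem in each half-disc. It gives $\varepsilon>0$, independent of $k$, such that
$$|\Gamma(\tau,p)|\le C_k'(1+|p|)^{-\varepsilon k}\qquad(|\tau|\le\varrho/2).$$
Since $k$ is arbitrary, Fourier inversion and Cauchy's estimates give joint smoothness. ∎

For $u\in u_0+\mathcal C$ we have $y_u=\exp(-\nabla(u-u_0)/2)\,y_0$. By Lemma 4 these group elements stay in a compact subset of $T$. Since $\Theta$ is a $T$-eigensection and $X$ is compact,
$$C^{-1}\le|\Theta|^2_{\omega_0}(y_u)\big/|\Theta|^2_{\omega_0}(y_0)\le C. \tag{23}$$

**Potentials lie in $\mathcal U$.** Let $\varphi\in\mathcal H$, and let $u_t$ be the potential of $t\varphi$. Step 3 of §4 gives $\dot u_t=-\varphi\circ y_{u_t}$. Moser's isotopy sends $y_0(\lambda)$ into $\mu_t^{-1}(\lambda)=T_c\,y_{u_t}(\lambda)$. Hence on $X^\circ$
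$$(u_1-u_0)\circ\mu_0^+=-\int_0^1\varphi\circ\psi_t\,dt .$$
The right side is smooth on $X$, so $u_1-u_0\in\mathcal C$. Theorem A gives $\mathcal M_{u_1}>0$. The determinant condition follows from (7) and (23), since any two volume forms on $X$ are comparable.

The map $\varphi\mapsto u$ is injective, because $\varphi(y_u)=-u-\phi_{0,\lambda}(y_u)$ and $Ky_u(\Delta^\circ)$ is dense.

**Every element of $\mathcal U$ is a potential.** Let $u=u_0+f\in\mathcal U$. We have $\Psi_1\circ\Xi_{u_0}=\Xi_u$. By (17) and (23), the Jacobian $\Psi_1^*\omega_0^n/\omega_0^n$ has a positive lower bound on $X^\circ$, hence on $X$. So $\Psi_1$ is a covering of the simply connected manifold $X$. It is therefore an equivariant diffeomorphism.

Define $\varphi\in C^\infty(X)^K$ by
$$\varphi\circ\Psi_1=-F-4\int_0^1(1-t)\,\big|\partial_\tau\Psi_\tau|_{\tau=t}\big|_{h_0}^2\,dt. \tag{24}$$
Let $(\omega,\mu)$ be the equivariant form with $\omega=\omega_0+i\partial\bar\partial\varphi$, and let $\phi=\phi_0+\varphi$.

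For $a\in\mathfrak a$, (12) and (14) give $\hat a\hat a\,\phi_{0,\lambda}=4h_0(a,a)$ on $X_0$. Apply Taylor's formula to $\phi_{0,\lambda}$ along $t\mapsto\Psi_t(y_0(\lambda))$, which starts at a critical point. Together with (24), this gives
$$\phi_\lambda(y_u(\lambda))=-u(\lambda). \tag{25}$$

We claim that $y=y_u(\lambda)$ is a critical point of $\phi_\lambda$. Differentiating (25) and using $s(y)=\nabla u$ shows that $d\phi_\lambda$ vanishes on the vectors $\partial_jy_u$.

Next, at $y$ the identity $\xi\phi_\lambda=\lambda(\xi)-\mu_\xi$ holds on $\mathfrak p$ by (14), and on $\mathfrak g_y$ by (15). So it holds on $\mathfrak g$. For $\xi\in\mathfrak k$ the right side is imaginary, so $d\phi_\lambda(\hat\xi)=0$.

By Lemma 2, $d\Xi_u$ is onto, so the claim follows. Thus $\mu(y_u(\lambda))=\lambda$.

By (18), $\Psi_1^*\omega^n=\omega_0^n$ on $X^\circ$, hence on $X$. So $\omega$ is nondegenerate everywhere. By Lemma 3 it is positive at some point, so it is Kähler. By (25) and Step 3 of §4, its symplectic potential is $u$.

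**Convexity.** We now know that $\mathcal U$ is the set of potentials, so it does not depend on the base point. It suffices to consider $u_t=u_0+tf$ with $u_1\in\mathcal U$.

Fix $\lambda$. For $\tau$ in the strip $0\le\operatorname{Re}\tau\le1$, define $\mathcal M(\tau)$ by (5) as follows. The upper left block is $\nabla^2u_{\operatorname{Re}\tau}$. The matrices $R,S$ are given by (4) at the complex point $s=\nabla u_0+\tau\nabla f$, and $\bar R,\bar S$ are their conjugates.

The entries of $\mathcal M(\tau)$ are bounded harmonic functions of $\tau$. By (4), $\mathcal M(\tau)$ is conjugate to $\mathcal M_{u_{\operatorname{Re}\tau}}$ by a diagonal unitary matrix. Poisson's formula therefore expresses $\mathcal M_{u_t}$ as an average of unitary conjugates of $\mathcal M_{u_0}$ and $\mathcal M_{u_1}$, with total masses $1-t$ and $t$. So $\mathcal M_{u_t}>0$. By concavity of $\log\det$,
$$\log\det\mathcal M_{u_t}\ge(1-t)\log\det\mathcal M_{u_0}+t\log\det\mathcal M_{u_1}.$$
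Thus $u_t\in\mathcal U$.

**Geodesics.** Let $\varphi_t$ correspond to $u_t$. By Lemma 5 and (24) applied to $tf$, the function $\varphi_t(x)$ is smooth on $[0,1]\times X$.

Differentiating (25) in $t$ gives $\dot\varphi_t(y_{u_t}(\lambda))=-f(\lambda)$. So $\dot\varphi_t=-f\circ\mu_t^+$, and (21) gives $\partial\dot\varphi_t=h_t(\cdot,\nabla f)$. The velocity of $y_{u_t}$ is the real vector associated with $-\frac12\nabla f$. Differentiating once more gives
$$\ddot\varphi_t=h_t(\nabla f,\nabla f)=|\partial\dot\varphi_t|^2_{h_t}$$
on a dense set, hence everywhere. This is the geodesic equation. ∎

## 8. The Mabuchi functional: proof of Theorem D

Let $f\in\mathcal C$. By Lemma 4 it extends to a Lipschitz function on $\mathbb A$. We first prove that, for any invariant Kähler form $\omega\in[\omega_0]$,
$$\int_\Delta\big(f\operatorname{Scal}+\langle z,\nabla f\rangle\big)\Pi\,d\lambda=\int_{\partial\Delta}f\,\Pi\,d\varsigma+\int_\Delta f\sum_\alpha\frac{\varkappa(H_\alpha)}{\lambda_\alpha}\,\Pi\,d\lambda. \tag{26}$$

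Assume $c_1>0$, and choose $k$ such that $K_X^{-1}\otimes\mathcal L_1^k$ is very ample. Using this bundle and its section $\Theta v_1^k$, the pair $(\omega+\epsilon\rho,\ \mu_\epsilon=\mu+\epsilon Z)$ has the form required in §2.2 for small $\epsilon\ge0$. By §4 its polytope is $\epsilon\varkappa+\Delta_\epsilon$, where
$$\Delta_\epsilon=\{\lambda\in\mathbb A:\ \ell_D(\lambda)+\epsilon\operatorname{ord}_D\Theta\ge0\ \ \forall D\}.$$
By (18), for a fixed constant $C_3>0$,
$$\int_Xf(\mu_\epsilon^+-\epsilon\varkappa)\,(\omega+\epsilon\rho)^n=C_3\int_{\Delta_\epsilon}f(\lambda)\,\Pi(\lambda+\epsilon\varkappa)\,d\lambda .$$

The map $\mu_\epsilon^+$ is uniformly Lipschitz in $\epsilon$. The diffeomorphisms of Theorem A depend smoothly on $\epsilon$. So at $y=y_u(\lambda)$ we can write $\mu_\epsilon(y)=k_\epsilon\mu_\epsilon^+(y)$, smoothly in $\epsilon$, with $k_0=1$. Differentiating and restricting to $\mathfrak t$ shows that $\mu^+_\epsilon(y)$ has derivative $\varkappa+z$ at $\epsilon=0$. Taking right derivatives of the integral identity, by dominated convergence, gives (26).

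Now follow the geodesic $u_t=u_0+tf$. By definition of the Mabuchi functional,
$$\frac d{dt}\mathcal K(u_t)=-\frac1{C_3}\int_X\dot\varphi_t\,(\operatorname{Scal}-\overline{\operatorname{Scal}})\,\omega_t^n=\int_\Delta f\,(\operatorname{Scal}-\overline{\operatorname{Scal}})\,\Pi\,d\lambda .$$
By (22) and (8),
$$\frac d{dt}\log\det\mathcal M_{u_t}=\sum_{j,k} W^{jk}\partial_j\partial_kf+\sum_j\gamma_j\partial_jf=\frac1\Pi\sum_{j,k}\partial_k(\Pi W^{jk}\partial_jf)+\langle z,\nabla f\rangle .$$
By (19) and (21), the first term on the right is $-\operatorname{tr}_{\omega_t}i\partial\bar\partial\dot\varphi_t$. It is uniformly bounded, and its integral against $\Pi\,d\lambda$ is zero. The second term is also uniformly bounded. Substituting in (26) and integrating over $t\in[0,1]$ proves the theorem. ∎

## 9. An example

Let $G=SL_2\times\mathbb C^*$. Let $E_{\pm\alpha}$ be the standard root vectors, $e_1=H_\alpha$, and $e_2$ the generator of the second factor. Consider any smooth projective embedding of $G/H$, where $H$ is the one-dimensional torus with
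$$\mathfrak h=\mathbb C(E_\alpha+E_{-\alpha}+ke_2),\qquad k\in\mathbb Z .$$
For $k\ne0$ this space is not horosymmetric: $\mathfrak h$ contains no nonzero nilpotent element and is not the fixed algebra of an involution.

Let $d=\vartheta(E_\alpha+E_{-\alpha}+ke_2)$. Equation (2) gives $g_\lambda=\exp(pE_\alpha)$ with $p=(d-k\lambda_2)/\lambda_1$. Put $v=e^{-\partial_1u}$ and $t=(1-p^2)v^2$. Then $R=v\,(p,k)^t$ and $S=\lambda_1t$. Hence
$$(W^{jl})^{-1}=\nabla^2u-\frac{2v^2}{\lambda_1(1+t)}\begin{pmatrix}p^2&pk\\ pk&k^2\end{pmatrix},\qquad \det\mathcal M_u=\frac{\lambda_1^2(1-t^2)}{\det(W^{jl})}.$$
So, in contrast with the toric case, the metric in the torus directions is not the inverse Hessian of $u$.

As a check, drop the factor $\mathbb C^*$ and take $X=\mathbb P^1\times\mathbb P^1$, one of Spiro's non-standard manifolds. For $\omega=a\,\omega_{FS}+b\,\omega_{FS}$ one has $|d|=|a-b|$, $\ \Delta=[|d|,a+b]$ and $t=(a+b-\lambda)/(a+b+\lambda)$. Formulas (5), (8) and (11) give
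$$W^{11}=\frac{(a+b)((a+b)^2-\lambda^2)(\lambda^2-d^2)}{4ab\lambda^2},\qquad Z(e_1)=\frac{(a+b)(\lambda^2-d^2)}{ab\lambda},\qquad \operatorname{Scal}=\frac2a+\frac2b .$$
The last value is the scalar curvature of the product metric.

## References

- [Ab] M. Abreu, *Kähler geometry of toric varieties and extremal metrics*, Internat. J. Math. 9 (1998); *Kähler geometry of toric manifolds in symplectic coordinates*, Fields Inst. Commun. 35 (2003).
- [BHKMN] T. Baier, J. Hilgert, O. Kaya, J. Mourão, J. Nunes, *Quantization in fibering polarizations, Mabuchi rays and geometric Peter–Weyl theorem*, arXiv:2301.10853.
- [BLV] M. Brion, D. Luna, T. Vust, *Espaces homogènes sphériques*, Invent. Math. 84 (1986).
- [Br] M. Brion, *Sur l'image de l'application moment*, Lecture Notes in Math. 1296 (1987).
- [De1] T. Delcroix, *Kähler–Einstein metrics on group compactifications*, arXiv:1510.07384.
- [De2] T. Delcroix, *Kähler geometry of horosymmetric varieties, and application to Mabuchi's K-energy functional*, arXiv:1712.00221.
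- [De3] T. Delcroix, *K-stability of Fano spherical varieties*, Ann. Sci. Éc. Norm. Supér. 53 (2020).
- [De4] T. Delcroix, *The Yau–Tian–Donaldson conjecture for cohomogeneity one manifolds*, arXiv:2011.07135.
- [Do1] S. Donaldson, *Symmetric spaces, Kähler geometry and Hamiltonian dynamics*, Amer. Math. Soc. Transl. 196 (1999).
- [Do2] S. Donaldson, *Scalar curvature and stability of toric varieties*, J. Differential Geom. 62 (2002).
- [Do3] S. Donaldson, *Kähler geometry on toric manifolds, and some other manifolds with large symmetry*, arXiv:0803.0985.
- [Gua] D. Guan, *On modified Mabuchi functional and Mabuchi moduli space of Kähler metrics on toric bundles*, Math. Res. Lett. 6 (1999).
- [Gui] V. Guillemin, *Kaehler structures on toric varieties*, J. Differential Geom. 40 (1994).
- [Ki] F. Kirwan, *Convexity properties of the moment mapping III*, Invent. Math. 77 (1984).
- [Kn1] F. Knop, *The asymptotic behavior of invariant collective motion*, Invent. Math. 116 (1994).
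- [Kn2] F. Knop, *Convexity of Hamiltonian manifolds*, arXiv:math/0112144.
- [Kn3] F. Knop, *Automorphisms of multiplicity free Hamiltonian manifolds*, arXiv:1002.4256.
- [LV] L. Lempert, L. Vivas, *Geodesics in the space of Kähler metrics*, arXiv:1105.2188.
- [LZZ] Y. Li, B. Zhou, X. Zhu, *K-energy on polarized compactifications of Lie groups*, arXiv:1701.00306.
- [Mu] D. Mumford, appendix to L. Ness, *A stratification of the null cone via the moment map*, Amer. J. Math. 106 (1984).
- [Se] S. Semmes, *Complex Monge–Ampère and symplectic manifolds*, Amer. J. Math. 114 (1992).
- [Sp] A. Spiro, *The Ricci tensor of an almost homogeneous Kähler manifold*, arXiv (2001); Adv. Geom. 3 (2003).
- [WN] D. Witt Nyström, *Transforming metrics on a line bundle to the Okounkov body*, Ann. Sci. Éc. Norm. Supér. 47 (2014).
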